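\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Coarse co-Hopficity of irreducible lattices]{Coarse co-Hopficity of irreducible lattices in semi-simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

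\begin{abstract}
We prove that an irreducible lattice in a semi-simple Lie group is coarsely co-Hopf unless it is virtually free. That is, each of its coarse self-embeddings is a quasi-isometry. In rank one this answers a question of Kapovich and Lukyanenko. If there are no rank-one factors, then even a Lipschitz map of bounded multiplicity from the lattice to the symmetric space is at bounded distance from an isometry.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{co-Hopf} if all of its injective endomorphisms are onto. Kapovich and Lukyanenko \cite{KL} introduced two large-scale versions of this property. A map $f$ between metric spaces is a \emph{coarse embedding} if
\[
\rho_-(d(x,y))\le d(f(x),f(y))\le \rho_+(d(x,y))
\]
for some non-decreasing functions $\rho_\pm$ tending to infinity. It is a \emph{quasi-isometric embedding} if $\rho_\pm$ can be taken affine, and it is \emph{coarsely surjective} if a bounded neighborhood of its image is the whole target. A space is \emph{coarsely co-Hopf} (respectively, \emph{quasi-isometrically co-Hopf}) if all of its coarse (respectively, quasi-isometric) self-embeddings are coarsely surjective. A coarsely surjective coarse embedding between finitely generated groups is a quasi-isometry. The coarse property is the one that applies to injective homomorphisms, since these may be distorted.

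\begin{example}\label{ex:free}
A non-abelian free group contains a copy of itself of infinite index. So non-uniform lattices in $\mathrm{PSL}_2(\R)$ are not coarsely co-Hopf. Uniform lattices are always coarsely co-Hopf, by Poincar\'e duality (Lemma~\ref{lem:PD}).
\end{example}

\begin{example}
Horospheres give coarse embeddings of $\Z^{n-1}$ into $\Hyp^n_\R$. Thus coarse embeddings obey no Morse lemma and can lower the rank, and the usual tools of quasi-isometric rigidity do not apply to them.
\end{example}

The main theorem of \cite{KL}, which builds on work of Schwartz \cite{Sch}, says that non-uniform lattices in rank-one groups other than $\mathrm{Isom}(\Hyp^2_\R)$ are quasi-isometrically co-Hopf. That paper asks whether they are coarsely co-Hopf, and what happens in higher rank. Fisher and Nguyen \cite{FN} proved quasi-isometric co-Hopficity for non-uniform lattices in simple groups of higher rank, and observed that it is implicit in Eskin's work \cite{Esk}. (They use the words ``coarsely co-Hopfian'' for the quasi-isometric property.) Nguyen \cite{Ng} extended their rigidity theorem to semi-simple groups without rank-one factors. All these results, like those of Fisher and Whyte \cite{FW} on symmetric spaces, assume a linear lower bound on distances. For coarse embeddings of symmetric spaces, Bensaid \cite{Ben} proved that the rank cannot drop if the domain has no Euclidean factor.

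\begin{conv}
Throughout, $G$ is a non-trivial connected semi-simple Lie group with trivial center and no compact factors. Its symmetric space carries the metric given by the Killing form.
\end{conv}

Our main result removes the linear lower bound, in every rank.

\begin{thm}\label{thm:A}
An irreducible lattice in $G$ is coarsely co-Hopf if and only if it is not a non-uniform lattice in $\mathrm{PSL}_2(\R)$. Moreover, if $G\neq\mathrm{PSL}_2(\R)$, then every coarse embedding between two irreducible non-uniform lattices in $G$ is a quasi-isometry.
\end{thm}

At both ends of the range of ranks we prove more. In rank one, symmetry is not needed.

\begin{thm}\label{thm:B}
Let $M,M'$ be complete, non-compact, finite volume manifolds of pinched negative curvature and of the same dimension $n\ge3$. Then every coarse embedding $\pi_1(M)\to\pi_1(M')$ is a quasi-isometry.
\end{thm}

In higher rank, no lower bound on distances is needed. Following \cite{BST}, call a map from a finitely generated group \emph{regular} if it is Lipschitz and the preimages of unit balls have uniformly bounded cardinality. Coarse embeddings are regular.

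\begin{thm}\label{thm:C}
Suppose that $G$ has no factor of real rank one. Let $X$ be its symmetric space, $o\in X$, and $\Gamma<G$ any lattice. For every regular map $f:\Gamma\to X$ there is an isometry $\theta$ of $X$ with $\sup_{\gamma\in\Gamma}d(f(\gamma),\theta\gamma o)<\infty$.
\end{thm}

It follows, for instance, that every injective Lipschitz self-map of $\mathrm{SL}_n(\Z)$, $n\ge3$, is at bounded distance from an isomorphism between subgroups of finite index.

\begin{example}
Regular maps are not rigid in rank one. The reflection group of the regular ideal octahedron is a non-uniform lattice in $\mathrm{Isom}(\Hyp^3_\R)$. Folding it along a wall is a two-to-one Lipschitz map that is not coarsely surjective.
\end{example}

Here is the plan of the proof. If $G$ has a rank-one factor, a non-uniform irreducible lattice acts cocompactly on the complement of a family of disjoint horoballs. The image of a horosphere separates the target, as in \cite{FS,Sch,KK}, and so it divides the cusps into two classes. Everything reduces to showing that one class is a single cusp. In negative curvature, any other division yields a bounded flow across the image, and this forces exponential growth. The argument combines the flow criterion for non-amenability \cite{BW} with the existence of bounded primitives in negative curvature; compare \cite{Mil}. See \cite{BGT} for other results on separation by sets of slow growth. In real rank at least two we use instead the infinite groups that fix two cusps.

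If $G$ has no rank-one factor, we let $G$ act on a space of regular maps, in the spirit of \cite{Sha}. As in \cite{BFH}, we study the Lyapunov exponents of measures invariant under a solvable subgroup. A measurable version of the incidence arguments of Mostow and Tits bounds these exponents. An averaging argument of Chaika and Eskin \cite{CE} transfers the bound to each individual map, and counting volume gives the opposite bound. The use of almost every flat to handle the cusps comes from \cite{Esk,Dru}.

We do not settle the case of reducible lattices. A virtually free factor is an obstruction, and it may be the only one.

\begin{prob}
Is a product of irreducible lattices, none of them virtually free, coarsely co-Hopf?
\end{prob}

\section{Truncated Spaces}\label{sec:trunc}

Our statements are unaffected by passing to subgroups of finite index. We therefore assume that all lattices are torsion-free and preserve orientation. We write $N_r$ for closed $r$-neighborhoods. Homology has coefficients in $\Z/2$.

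\begin{lemma}[\cite{KK}; see also \cite{KL,Li}]\label{lem:PD}
A coarse embedding between the fundamental groups of two closed aspherical manifolds of the same dimension is coarsely surjective.
\end{lemma}

We also use an elementary fact about subgroups $\Lambda_1,\Lambda_2$ of a finitely generated group: $N_r(\Lambda_1)\cap N_r(\Lambda_2)$ lies in a bounded neighborhood of $\Lambda_1\cap\Lambda_2$. In particular, subgroups at finite Hausdorff distance are commensurable.

\subsection{Horoballs}

\begin{defi}
Let $\Gamma$ be a discrete group of isometries of a Hadamard manifold $X$ of dimension $n$. Suppose that $\Gamma$ preserves a family of open horoballs $B_p$, at distance at least $1$ from each other, and acts cocompactly on $\Omega=X\setminus\bigcup B_p$. We call $\Omega$ a \emph{truncated space} and the indices $p$ \emph{cusps}. We write $\sigma_p=\partial B_p$, $\Gamma_p$ for the stabilizer of $B_p$, and $\Gamma_{pq}=\Gamma_p\cap\Gamma_q$. From now on, ``horosphere'' means one of the $\sigma_p$.
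\end{defi}

We give $\Omega$ the metric restricted from $X$, so that it is coarsely equivalent to $\Gamma$. The group $\Gamma_p$ acts cocompactly on $\sigma_p\cong\R^{n-1}$. Both $\Omega$ and $\sigma_p$ are contractible, and hence uniformly contractible. We need two cases.

\smallskip
\noindent\textbf{(N)} The curvature of $X$ is pinched and at most $-1$, $n\ge3$, and $X/\Gamma$ is non-compact of finite volume. Then a truncated space exists, each $\Gamma_p$ is virtually nilpotent, and $\Gamma_{pq}=1$ for $p\ne q$ \cite{Eb}.

\smallskip
\noindent\textbf{(Q)} The group $G$ has real rank at least two and has a rank-one factor, and $\Gamma$ is an irreducible non-uniform lattice. By arithmeticity \cite{Mar}, $\Gamma$ is an arithmetic subgroup of $\mathbf G=\mathrm{Res}_{k/\Q}\mathbf H$, with $\mathbf H$ absolutely simple and adjoint. The rank-one factor forces $\mathbf G$ to have $\Q$-rank one. By reduction theory \cite{BS,Pr} there is a truncated space whose cusps are the proper parabolic $\Q$-subgroups. Two distinct ones meet in a Levi subgroup that is anisotropic modulo its center. Hence $\Gamma_{pq}$ has infinite index in $\Gamma_p$, and it is the fundamental group of a closed aspherical manifold of dimension
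\[
m=\dim X-\dim U-1\ \ge\ \operatorname{rank}G-1\ \ge\ 1,
\]
where $U$ is the unipotent radical of the parabolic subgroup. The ratio $\dim U/\dim G$ equals the corresponding ratio for a minimal parabolic subgroup of the rank-one factor. So $m$ depends only on $G$.

\smallskip
In both cases, distinct horospheres are at infinite Hausdorff distance.

\subsection{Mappings between truncated spaces}

Until the end of Section~\ref{sec:horo}, $\Omega\subset X$ and $\Omega'\subset X'$ are truncated spaces for $\Gamma$ and $\Gamma'$. They are either both of type (N) with the same $n$, or both of type (Q) with the same $G$. We fix a coarse embedding $f:\Omega\to\Omega'$. By uniform contractibility we may assume that $f$ is continuous; it is then proper. Put $S_p=f(\sigma_p)$.

By cocompactness there is a constant $D$ such that each point of $\Omega'$ is joined to three different horospheres by paths of length less than $D$ that lie, apart from their endpoints, in the interior of $\Omega'$.

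Alexander duality identifies the Borel--Moore group $H^{BM}_{n-1}(Z)$ of a closed proper subset $Z\subset X'$ with $\tilde H^0(X'\setminus Z)$. So $f_*[\sigma_p]$ defines a locally constant function
\[
b_p:X'\setminus S_p\to\Z/2,
\]
up to an additive constant, which we fix. The sum $b_p(x)+b_p(y)$ is the intersection number of $f|_{\sigma_p}$ with any path from $x$ to $y$. We call $b_p(x)$ the \emph{color} of $x$. Each open horoball $B_{p'}$ of $X'$ misses $S_p$, so it has a single color $b_p(p')$. We assign this color also to $p'$ and to $\sigma_{p'}$. A ball that meets horospheres of both colors must meet $S_p$. For cusps $p',q'$ of the target, put
\[
T(p',q')=\{p: b_p(p')\ne b_p(q')\}.
\]

\begin{lemma}\label{lem:sep}
\begin{enumerate}
\item For all $p$ and $r$ there is $R$ such that $N_r(S_p)\cap\Omega'$ is null-homotopic in $N_R(S_p)\cap\Omega'$.
\item For each $p$, both colors occur among the cusps of $\Omega'$.
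\item Each set $T(p',q')$ is finite and has even cardinality.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangulate $X'$ equivariantly, and let $Y$ be the union of the simplices meeting $N_r(S_p)$. Since $\sigma_p$ is uniformly contractible, a coarse inverse of $f$ on the vertices extends to a proper continuous map $\pi:Y\to\sigma_p$. Both $\pi f$ and $f\pi$ move points a bounded distance. On $Y\cap\Omega'$, the inclusion is therefore boundedly homotopic in $\Omega'$ to $f\pi$, which factors through the contractible space $\sigma_p$. This gives (1).

Likewise $\pi f$ is properly homotopic to the identity of $\sigma_p$. So $f_*[\sigma_p]\ne0$ in $H^{BM}_{n-1}(N_r(S_p))$, which means that both colors occur outside $N_r(S_p)$. A point outside $N_D(S_p)$ has the color of a horoball within distance $D$ of it. This gives (2).

For (3), take a compact path from $B_{p'}$ to $B_{q'}$. As $f$ is proper, it meets only finitely many $S_p$. Its total intersection number with $f|_{\partial\Omega}$ is zero, because this cycle bounds $f|_\Omega$, whose image misses the endpoints of the path.
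\end{proof}

\begin{lemma}\label{lem:crit}
Suppose that for each $p$, one of the two values of $b_p$ is taken at exactly one cusp $p^*$. Then $f$ is coarsely surjective.
\end{lemma}

\begin{proof}
Each point of $\sigma_{p^*}$ is within $D$ of a horosphere of the other color, so $\sigma_{p^*}\subset N_D(S_p)$. By Lemma~\ref{lem:PD}, $\sigma_{p^*}$ and $S_p$ are at finite Hausdorff distance. Hence $p\mapsto p^*$ is injective. If a cusp $q'$ were not in its image, we would have $T(p^*,q')=\{p\}$, contrary to Lemma~\ref{lem:sep}(3). So every horosphere of $\Omega'$ lies in $N_D(f(\Omega))$, and $\Omega'\subset N_{2D}(f(\Omega))$.
\end{proof}

\section{Images of Horospheres}\label{sec:horo}

We now verify the hypothesis of Lemma~\ref{lem:crit}. Fix a cusp $p$ of $\Omega$ and write $S=S_p$. Constants may depend on $S$.

\subsection{Negative curvature}

In this subsection we are in case (N).

\begin{lemma}\label{lem:holes}
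For every $r$ there is $R$ with the following property. If $\sigma'$ is a horosphere of $\Omega'$ and $x\in\sigma'\setminus N_R(S)$, then $x$ lies in an unbounded component of $\sigma'\setminus N_r(S)$.
\end{lemma}

\begin{proof}
Let $R_1\ge r$ be given by Lemma~\ref{lem:sep}(1) for $r+1$, and put $R=R_1+D$. Suppose that the component of $x$ is bounded. Triangulate $\sigma'$ with mesh less than $1$, and let $V$ be the sum of the top-dimensional simplices meeting this component. Then $\partial V$ lies in $N_{r+1}(S)$, so it bounds a chain $c$ in $N_{R_1}(S)\cap\Omega'$.

The compact $(n-1)$-cycle $V+c$ lies in $\Omega'$. Its winding number vanishes on every horoball, since horoballs are connected and unbounded. However, we can leave the horoball of $\sigma'$ at $x$ and enter another horoball along a path of length less than $D$ through the interior of $\Omega'$. This path crosses $V$ once and misses $c$, a contradiction.
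\end{proof}

\begin{lemma}\label{lem:deep}
For all $r$ and $D_1$ there is $R$ with the following property. If two distinct horospheres pass within $D_1$ of $x\in\Omega'$, then one of them contains a point of $B(x,R)\setminus N_r(S)$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $R\to\infty$. After translating by $\Gamma'$ and passing to a subsequence, we may assume that the points $x$ stay bounded and that the two horospheres $\sigma',\sigma''$ are fixed. Coarse inverses of the translates of $f$ map larger and larger parts of $\sigma'\cup\sigma''$ into $\sigma_p$, with uniform control functions. Normalize them by $\Gamma_p$ and take a pointwise limit on a net. The result is a coarse embedding $\sigma'\cup\sigma''\to\sigma_p$. By Lemma~\ref{lem:PD}, its restrictions to $\sigma'$ and to $\sigma''$ are both coarsely surjective. So $\sigma'$ and $\sigma''$ are at finite Hausdorff distance, which is false.
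\end{proof}

The next lemma is the step that fails for $n=2$.

\begin{lemma}\label{lem:prim}
A smooth bounded closed $(n-1)$-form $\omega$ on $X'$ supported in $\Omega'$ has a smooth bounded primitive supported in $N_1(\Omega')$.
\end{lemma}

\begin{proof}
Since the curvature is at most $-1$, coning to a point turns a bounded closed $k$-form on a convex set, $k\ge2$, into a primitive whose sup norm is at most $1/(k-1)$ times as large. Let $\eta_0$ be the primitive of $\omega$ obtained by coning to a point $o$. It is closed on each horoball $B$.

We claim that $\eta_0|_B=d\zeta_B$ with $\zeta_B$ bounded independently of $B$. For $n\ge4$, cone again inside $B$. For $n=3$, the integral of $\eta_0$ along a geodesic segment equals the integral of $\omega$ over the cone from $o$ to the segment. This cone has area at most $\pi$, so a primitive of $\eta_0|_B$ has oscillation at most $\pi\|\omega\|_\infty$.

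Choose smooth functions $\chi_B$ supported in $B$, equal to $1$ at depth at least $1$, and with uniformly bounded gradients. Then $\eta_0-\sum_Bd(\chi_B\zeta_B)$ is the required primitive.
\end{proof}

\begin{prop}\label{prop:N}
In case \textup{(N)}, one of the two colors is taken at exactly one cusp.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:sep}(2), the alternative is that each color is taken at least twice. Assume this. Fix $o$ in the interior of $\Omega'$, and enlarge $D$ so that two horospheres of each color pass within $D$ of $o$. Map a Cayley graph of $\Gamma'$ equivariantly into the interior of $\Omega'$, with vertex set $\Gamma'o$ and edges of length at most $E$.

\emph{Step 1: the interface.} For each vertex $v$, let $\beta(v)\in\{0,1\}$ be a color shared by two of the horospheres within $D$ of $v$. If $d(v,S)>D$, then $\beta(v)$ is the color of $v$. Let $\cD$ be the set of vertices that have two horospheres of each color within $D+E$. Then
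\[
o\in\cD\subset N_{D+E}(S),
\]
and $\cD$ contains both ends of every edge along which $\beta$ changes.

Choose an equivariant family of compactly supported smooth functions $\psi_v\ge0$ with $\sum\psi_v=1$ on $N_2(\Omega')$ and $\psi_v=1$ near $v$. Extend $\beta$ to $X'$ as $\sum\beta(v)\psi_v$. Then $d\beta$ is bounded, and on $N_1(\Omega')$ it is supported within bounded distance of $\cD$.

Choose, again equivariantly, $n$-forms $\nu_v$ of integral $1$ supported where $\psi_v=1$, and for each oriented edge $e=(v,w)$ an $(n-1)$-form $\omega_e$ with $d\omega_e=\nu_w-\nu_v$. All these forms are taken with compact support in the interior of $\Omega'$. By Stokes' theorem,
\begin{equation}\label{eq:edge}
\int d\beta\wedge\omega_e=\beta(v)-\beta(w).
\end{equation}
Fix $r>D$ so large that $d\beta\wedge\omega_e=0$ for every edge $e$ outside $N_r(S)$.

\emph{Step 2: a flow across the interface.} For each $v\in\cD$ we construct a bi-infinite edge path $\ell_v$. It comes in along a ray of color $1$, follows a segment of uniformly bounded length through $v$, and leaves along a ray of color $0$. Both rays avoid $N_r(S)$, and each edge is used a bounded number of times by all the $\ell_v$ together.

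There is $r_1$ such that every connected subset of $\Omega'$ is within Hausdorff distance $r_1$ of a connected subgraph. Let $R$ be given by Lemma~\ref{lem:holes} for $r+r_1$. Fix $v\in\cD$ and a color $i$. By Lemma~\ref{lem:deep} there is a point $y\in\Omega'$ of color $i$, at uniformly bounded distance from $v$, with $d(y,S)>R+D$. Take two horospheres within $D$ of $y$. Both have color $i$.

For at least one of these two, say $\sigma'$, the point of $\sigma'$ closest to $o$ is at uniformly bounded distance from $y$. Indeed, by hyperbolicity, the geodesic from $y$ to $o$ stays uniformly close to each of the two horoballs until it passes uniformly close to that horoball's point closest to $o$. It cannot stay close to both for long. Consequently, each horosphere is selected as $\sigma'$ by a bounded number of vertices $v$.

By Lemma~\ref{lem:holes}, an unbounded connected subset of $\sigma'\setminus N_{r+r_1}(S)$ passes within $D$ of $y$. So there is a simple edge ray of color $i$ that starts at bounded distance from $v$, avoids $N_r(S)$, and stays in $N_{r_1}(\sigma')$. Join the two rays through $v$ to get $\ell_v$. Only boundedly many horospheres come within $r_1$ of a given edge, so the multiplicity is bounded.

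It follows that $\omega=\sum_{v\in\cD}\sum_{e\in\ell_v}\omega_e$ is a bounded closed form supported in $\Omega'$. Let $\eta$ be its primitive from Lemma~\ref{lem:prim}.

\emph{Step 3: growth.} Choose $C$ so that $N_1(\Omega')\cap\operatorname{supp}d\beta\subset N_C(\cD)$, and so that $\operatorname{supp}\omega_e\subset B(v,C)$ for all edges $e$ in the middle segment of $\ell_v$. Let $\cD_j$ be the set of points reached from $o$ by at most $j$ jumps of length at most $2C+1$ inside $\cD$. Take a smooth function $0\le\chi\le1$ that equals $1$ on $N_C(\cD_j)$, is supported in $N_{C+1}(\cD_j)$, and satisfies $|d\chi|\le2$. By Stokes' theorem,
\[
\int\chi\,d\beta\wedge\omega=\int d\chi\wedge d\beta\wedge\eta .
\]
By \eqref{eq:edge}, the path $\ell_v$ contributes $1$ to the left side if $v\in\cD_j$. It contributes $0$ if $v\notin\cD_{j+1}$, and $O(1)$ otherwise. The integrand on the right is bounded and is supported in $N_C(\cD_{j+1}\setminus\cD_j)$. Hence
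\[
|\cD_j|\le C'\bigl(|\cD_{j+1}|-|\cD_j|\bigr)
\]
with $C'$ independent of $j$, and $|\cD_j|$ grows exponentially.

On the other hand, $\cD\subset N_{D+E}(S)$. A coarse inverse of $f$ therefore maps $\cD_j$, with uniformly bounded fibers, into a ball of radius $O(j)$ in the word metric of $\Gamma_p$. Since $\Gamma_p$ has polynomial growth, this is a contradiction.
\end{proof}

\subsection{Rational rank one}

\begin{prop}\label{prop:Q}
In case \textup{(Q)}, one of the two colors is taken at exactly one cusp.
\end{prop}

\begin{proof}
For distinct cusps $x,y$ of $\Omega'$, define the \emph{line} $xy$ to be the set of cusps fixed by some finite index subgroup of $\Gamma'_{xy}$. If $x_1,y_1$ are distinct cusps on $xy$, then $\Gamma'_{xy}$ and $\Gamma'_{x_1y_1}$ are commensurable, by Lemma~\ref{lem:PD}. So two distinct cusps lie on exactly one line.

No line contains all cusps. Otherwise some element of infinite order would have a power in each proper parabolic $\Q$-subgroup. The identity component of the Zariski closure of the cyclic group it generates would lie in all of these subgroups. But their intersection is a proper normal $\Q$-subgroup, and so is trivial.

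Suppose that $T(x,y)$ contains $p$ and another cusp $q$. All $\Gamma'_{xy}$-translates of a compact path from $B_x$ to $B_y$ meet both $S_p$ and $S_q$. So an orbit of $\Gamma'_{xy}$ lies within bounded distance of both sets, and hence within bounded distance of the $f$-image of an orbit of $\Gamma_{pq}$. By Lemma~\ref{lem:PD}, it is at finite Hausdorff distance from that image. Thus the commensurability class of $\Gamma'_{xy}$, and with it the line $xy$, is determined by $p$ and $q$.

Now let $x_1\ne x_2$ have color $0$ and let $y_1\ne y_2$ have color $1$. Each of the four sets $T(x_i,y_j)$ contains $p$, and so contains another cusp by Lemma~\ref{lem:sep}(3). By the definition of $T$, every cusp belongs to an even number of these four sets. So each of the four lines $x_iy_j$ coincides with another one of them.

This forces the four cusps to be collinear. That is clear if $x_1y_1=x_2y_2$. Otherwise, by symmetry, $x_1y_1=x_1y_2=:\ell$. Then $x_2y_1$ equals either $\ell$ or $x_2y_2$. In the second case it contains $y_1$ and $y_2$, so again it equals $\ell$.

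If each color were taken at least twice, we could vary the four cusps and conclude that all cusps are collinear. So some color is taken at most once, and Lemma~\ref{lem:sep}(2) finishes the proof.
\end{proof}

\section{Regular Maps in Higher Rank}\label{sec:high}

In this section $G$ has no rank-one factor, $\Gamma<G$ is a lattice, and $X=G/K$ has base point $o$. Let $G=KAN$ be an Iwasawa decomposition, $M=Z_K(A)$, and $W$ the Weyl group. Let $\fa^+\subset\fa$ be the closed positive chamber, and define $\kappa:X\to\fa^+$ by $\kappa(ke^Ho)=H$. The restricted root spaces $\fg_\alpha$ have dimensions $m_\alpha$, and
\[
|H|^2=2\sum_{\alpha>0}m_\alpha\alpha(H)^2,\qquad 2\rho(H):=\sum_{\alpha>0}m_\alpha\alpha(H)=v\langle H_0,H\rangle ,
\]
where $v>0$ and $H_0$ is a unit vector. The vector $H_0$ is regular, and $-H_0\in WH_0$. For two maps from $\fa$ to $X$, the sign $\sim$ means that their distance at $H$ is $o(|H|)$.

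We use three standard facts. Geodesic rays that are sublinearly close are asymptotic. For $Y\in\fn$ we have $|Y|\le Ce^{Cd(o,\exp(Y)o)}$. The simple root spaces generate $\fn$.

\subsection{The space of maps}

Fix constants $L$ and $J$. Let $\cZ$ be the set of pairs $z=(F,g_0\Gamma)$, where $g_0\Gamma\in G/\Gamma$ and $F:X\to X$ is an $L$-Lipschitz map such that $F(o)=o$ and each open unit ball contains at most $J$ of the points $F(g_0\gamma o)$, $\gamma\in\Gamma$, counted with multiplicity. We call $g_0\Gamma o$ the set of \emph{lattice points} of $z$. Then
\begin{equation}\label{eq:count}
\text{$F$ maps at most $Ce^{CR}$ lattice points into any ball of radius $R$.}
\end{equation}
With the topology of locally uniform convergence, the projection $\cZ\to G/\Gamma$ is proper. Let $\cZ_0$ be its compact fiber over $\Gamma$. The group $G$ acts continuously on $\cZ$ on the right by
\[
z\cdot g=\bigl(b(z,g)^{-1}\circ F\circ g,\ g^{-1}g_0\Gamma\bigr),
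\]
where $b(z,g)\in NA$ is defined by $b(z,g)o=F(go)$. The map $b$ is a cocycle.

Call $g\in G$ \emph{shallow} for $z$ if the distance from $ge^Ho$ to the lattice points is $o(|H|)$. Almost every $g$ is shallow. Indeed, if $g$ is not, then for a sequence of balls centered at $0$ and exhausting $\fa$, a fixed proportion of the points $e^{-H}g^{-1}g_0\Gamma$ leaves every compact set. For almost every $g$ this is excluded by the pointwise ergodic theorem, since $A$ is ergodic on $G/\Gamma$.

\begin{lemma}\label{lem:collapse}
Let $z\in\cZ$, $g\in G$, $Y\in\fn$ and $H\in\fa$, and suppose that $|\Ad(e^{-tH})Y|$ grows exponentially as $t\to\infty$. Let $(y_t)$ be any path in $X$. Then the set of $s\in\R$ for which $g\exp(sY)$ is shallow and $d(F(g\exp(sY)e^{tH}o),y_t)=o(t)$ is null.
\end{lemma}

\begin{proof}
Put $x_{s,t}=g\exp(sY)e^{tH}o$. Given $\eps$, the set in question is covered by the sets $E(t_0)$ of those $s$ for which, for all $t\ge t_0$, the point $x_{s,t}$ is within $\eps t$ of a lattice point and $d(F(x_{s,t}),y_t)\le\eps t$. By \eqref{eq:count}, at most $Ce^{C\eps t}$ lattice points occur at time $t$. If $s$ and $s'$ give the same one, then $d(x_{s,t},x_{s',t})\le2\eps t$, and so
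\[
|s-s'|\,|\Ad(e^{-tH})Y|\le Ce^{C\eps t}.
\]
For small $\eps$, letting $t\to\infty$ shows that $E(t_0)$ is null.
\end{proof}

\subsection{Straight maps}

\begin{defi}
Let $\lambda:\fa\to\fa$ be linear. A point $z\in\cZ$ is \emph{$\lambda$-straight} if almost every $n\in N$ is shallow and admits $g_n\in G$ with $F(ne^Ho)\sim g_ne^{\lambda H}o$.
\end{defi}

\begin{prop}\label{prop:straight}
If $z$ is $\lambda$-straight, then $|\lambda H|\le|H|$ for all $H$. If moreover $\lambda$ is orthogonal, there is an isometry $\theta$ of $X$ such that $F(ne^Ho)\sim\theta(ne^Ho)$ for almost every $n\in N$.
\end{prop}

\begin{proof}
Let $N_0\subset N$ be the conull set in the definition.

\emph{Step 1: a map from $N$ to $N$.} Suppose that $\lambda H=0$ with $H\ne0$. After changing the sign of $H$, some positive root has $\alpha(H)<0$. Lemma~\ref{lem:collapse}, with $0\neq Y\in\fg_\alpha$ and $y_t=o$, then contradicts Fubini's theorem. So $\lambda$ is invertible.

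Replacing $\lambda$ by $w\lambda$ for some $w\in W$, we may assume that $H_1$ and $\lambda H_1$ both lie in the interior of $\fa^+$ for some $H_1$. The rays $ne^{tH_1}o$ are mutually asymptotic, and hence so are the rays $g_ne^{t\lambda H_1}o$. Thus all $g_n$ lie in a single coset $g_*NMA$, and
\begin{equation}\label{eq:phi}
F(ne^Ho)\sim g_*\phi(n)e^{\lambda H}o\qquad(n\in N_0)
\end{equation}
with $\phi(n)\in N$. The element $\phi(n)$ is determined by the limit of $F(ne^{-tH_1}o)$ in $\partial X$, so $\phi$ is measurable. Put $c(n,u)=\phi(n)^{-1}\phi(nu)$, so that $c(n,uu')=c(n,u)c(nu,u')$. Lemma~\ref{lem:collapse} with $H=-H_0$ shows that for each $0\ne Y\in\fn$,
\begin{equation}\label{eq:nontriv}
c(n,\exp sY)\ne1\quad\text{for almost every }(n,s).
\end{equation}

\emph{Step 2: root groups.} Let $\Psi$ be the set of indivisible positive roots, and put $U_\alpha=\exp(\fg_\alpha+\fg_{2\alpha})$ for $\alpha\in\Psi$. If $u\in U_\alpha$ and $\alpha(H)\ge0$, the rays $ne^{tH}o$ and $nue^{tH}o$ are asymptotic. By \eqref{eq:phi}, $\Ad(e^{-t\lambda H})\log c(n,u)$ stays bounded as $t\to\infty$. So each root $\beta$ occurring in $\log c(n,u)$ satisfies $\beta\circ\lambda\ge0$ on $\{\alpha\ge0\}$. That is, $\beta\circ\lambda$ is a positive multiple of $\alpha$.

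By \eqref{eq:nontriv} such a root exists. Hence there is a unique $\alpha'\in\Psi$ with $\alpha'\circ\lambda\in\R_{>0}\alpha$, and $c(n,u)\in U_{\alpha'}$ for $u\in U_\alpha$. The map $\alpha\mapsto\alpha'$ is injective, so it permutes $\Psi$. On rays it is induced by a linear isomorphism. It therefore preserves the simple roots, which span the extreme rays. It also preserves their adjacency, since two simple roots are adjacent exactly when the open cone they span contains a root.

\emph{Step 3: $\phi$ is affine.} All identities in this step hold for almost every $n$. Let $\alpha\ne\beta$ in $\Psi$, $u\in U_\alpha$ and $w\in U_\beta$. The root groups with roots in $\R_{\ge0}\alpha+\R_{>0}\beta$ generate a group $V$ that is normalized by $U_\alpha$ and meets it trivially. Define $V'$ in the same way from $\alpha',\beta'$. By Step 2, $c(n,V)\subset V'$. Writing $wu=uw_1$ with $w_1\in V$, we get $c(n,w)c(nw,u)=c(n,u)c(nu,w_1)$. Reducing modulo $V'$ gives
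\begin{equation}\label{eq:inv}
c(nw,u)=c(n,u)\qquad(u\in U_\alpha,\ w\in U_\beta,\ \beta\ne\alpha).
\end{equation}
Let $N_1$ be the subgroup of those $u\in N$ for which $c(\cdot,u)$ is essentially constant. The simple root groups generate $N$, so \eqref{eq:inv} shows that $U_\alpha\subset N_1$ whenever $\alpha$ is not simple.

Now let $\alpha$ be simple. As $G$ has no rank-one factor, there is an adjacent simple root $\beta$. For $u\in U_\alpha$ and $w\in U_\beta$ we have $uw=wux$, where $x$ is a product of elements of non-simple root groups. So $x\in N_1$. Put $a=c(n,u)$ and $y=c(n,w)$. By \eqref{eq:inv}, the commutator $a^{-1}y^{-1}ay$ equals $c(n,x)$, and so does not depend on $n$. Replace $n$ by $nu_1$ with $u_1\in U_\alpha$. This leaves $y$ unchanged and replaces $a$ by $a_1=c(nu_1,u)$. Hence $a_1a^{-1}\in U_{\alpha'}$ commutes with $y\in U_{\beta'}$.

Since $\langle\alpha',\beta'\rangle<0$, the representation theory of $\mathfrak{sl}_2$ gives
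\begin{equation}\label{eq:bracket}
[Y,Z]\ne0\quad\text{for all non-zero }Y\in\fg_{i\alpha'},\ Z\in\fg_{j\beta'}\qquad(i,j\in\{1,2\}).
\end{equation}
Different pairs $(i,j)$ give different root spaces, so non-trivial elements of $U_{\alpha'}$ and $U_{\beta'}$ never commute. Let $w$ range over a one-parameter subgroup of $U_\beta$. By \eqref{eq:nontriv}, $y\ne1$ almost always, and so $a_1=a$. Thus $c(\cdot,u)$ is invariant under $U_\alpha$ as well, and $u\in N_1$.

Therefore $N_1=N$, and $\phi(n)=\phi_0h(n)$ almost everywhere, where $h:N\to N$ is a measurable, hence continuous, homomorphism. By \eqref{eq:nontriv} its differential, also denoted $h$, is injective. So $h$ is an automorphism, and $h(U_\alpha)\subset U_{\alpha'}$.

\emph{Step 4: $h$ is graded.} Let $\alpha$ be simple and $0\ne Y\in\fg_\alpha$. Write $hY=Y_1+Y_2\in\fg_{\alpha'}+\fg_{2\alpha'}$. Since $h$ preserves $[\fn,\fn]$, we have $Y_1\ne0$. Suppose that $Y_2\ne0$. Take an adjacent simple root $\beta$ and $0\ne Z\in\fg_\beta$. At most one of two adjacent simple roots has a double that is a root, so $hZ\in\fg_{\beta'}$. By \eqref{eq:bracket}, $h[Y,Z]$ has non-zero components at the non-proportional roots $\alpha'+\beta'$ and $2\alpha'+\beta'$. This is impossible, as $h$ maps each root group into a root group.

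So $h\fg_\alpha\subset\fg_{\alpha'}$ for simple $\alpha$. Let $\tau$ be the linear extension of $\alpha\mapsto\alpha'$ from the simple roots. Taking brackets, $h\fg_\alpha\subset\fg_{\tau\alpha}$ for all $\alpha>0$. Since $h$ is bijective, $\tau$ permutes the positive roots and preserves multiplicities. By Step 2, $(\tau\alpha)\circ\lambda=s_\alpha\alpha$ with $s_\alpha>0$. Hence
\begin{equation}\label{eq:norm}
|\lambda H|^2=2\sum_{\alpha>0}m_\alpha s_\alpha^2\alpha(H)^2 .
\end{equation}

\emph{Step 5: $s_\alpha\le1$.} Fix $\eps>0$ and $0\ne Y\in\fg_\alpha$. There are $t_0$ and a set $E\subset N_0$ of positive measure on which $\phi=\phi_0h$ and on which the error in \eqref{eq:phi} at $H=-tH_0$ is at most $\eps t$ for $t\ge t_0$. Put $u_t=\exp(e^{-t\alpha(H_0)}Y)$, so that $u_t\to1$. By Steinhaus' theorem, for each large $t$ there is $n\in E$ with $nu_t\in E$. The points $ne^{-tH_0}o$ and $nu_te^{-tH_0}o$ are at distance $d(o,\exp(Y)o)$. Applying $F$ and \eqref{eq:phi}, we find
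\[
d\bigl(o,\exp(e^{(s_\alpha-1)t\alpha(H_0)}hY)o\bigr)\le2\eps t+O(1).
\]
As $\eps$ is arbitrary, $s_\alpha\le1$. By \eqref{eq:norm}, $|\lambda H|\le|H|$.

If $\lambda$ is orthogonal, then all $s_\alpha=1$. In that case $ne^H\mapsto h(n)e^{\lambda H}$ is an automorphism of $NA$, and hence a bi-Lipschitz homeomorphism of $X=NAo$. Since $X$ has no rank-one factor, every quasi-isometry of $X$ is at bounded distance from an isometry \cite{KlL,EF}. Composing that isometry with $g_*\phi_0$ gives $\theta$.
\end{proof}

\subsection{Invariant measures}

For $V\in\fa$ and $t>0$, consider the bounded continuous function $\Theta_{V,t}(z)=d(o,F(e^{tV}o))/t$ on $\cZ$. Let $\mathcal M$ be the set of probability measures on $\cZ$ that project to Haar measure on $G/\Gamma$ and are invariant under $A$ and under some Weyl conjugate of $N$. This set is weak-$*$ compact.

\begin{lemma}\label{lem:lyap}
For each $V\in\fa$ and $\eps>0$ there is $t$ such that $\int\Theta_{V,t}\,d\mu<|V|+\eps$ for all $\mu\in\mathcal M$.
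\end{lemma}

\begin{proof}
By subadditivity, $\int\Theta_{V,2^k}\,d\mu$ is non-increasing in $k$. It is also continuous in $\mu$. By compactness, it suffices to show that its limit is at most $|V|$ for each $\mu$. By symmetry we may assume that $\mu$ is $NA$-invariant. Its ergodic components still project to Haar measure, so we may assume that it is $NA$-ergodic. It is then $A$-ergodic, by the Mautner phenomenon.

We use the higher-rank Oseledets theorem \cite[Theorem~2.4]{BRH}. It says that a bounded linear cocycle over a probability-preserving $\Z^r$-action has, almost everywhere, an invariant splitting with subexponential angles, on whose summands the logarithmic growth is a linear functional of $H\in\Z^r$ up to $o(|H|)$. Apply it to $\Ad b(z,e^H)^{-1}$, with $H$ in a lattice of $\fa$, and embed $X$ as a totally geodesic subspace of the symmetric space of $\mathrm{GL}(\fg)$. The conclusion is that, for almost every $z$, the map $H\mapsto F(e^Ho)$ is sublinearly close to an affine map from $\fa$ to a flat of the larger space. The distance from this affine map to $X$ is convex and sublinear, hence constant. So its projection to $X$ is a parallel affine map. Thus
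\[
F(e^Ho)\sim g_ze^{\lambda_zH}o
\]
for some $g_z\in G$ and some linear $\lambda_z:\fa\to\fa$.

The $W$-orbit of $\lambda_z$ is determined by the limits of $\kappa(F(e^{tH}o))/t$, which are $A$-invariant. So we may take $\lambda_z=\lambda$ constant. The identity is shallow for almost every $z$. By $N$-invariance and Fubini's theorem, almost every $z$ is $\lambda$-straight. Proposition~\ref{prop:straight} now gives $\lim_t\int\Theta_{V,t}\,d\mu=|\lambda V|\le|V|$.
\end{proof}

\subsection{Generic flats}

We return to individual maps. Let $g\in G$ be random, with a smooth density $\mathsf p$ supported in a compact set $U$ so small that $U^{-1}U$ lies in the open cell $N^-MAN$. We say that a statement depending on $z$, $g$ and $t$ holds \emph{eventually} if the probability that it holds for all $t\ge t_0$ tends to $1$ as $t_0\to\infty$, \emph{uniformly in} $z\in\cZ_0$.

\begin{lemma}\label{lem:upper}
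For each $\eps>0$, eventually
\[
d(F(ge^Ho),F(ge^{H'}o))\le|H-H'|+\eps t\qquad\text{for all }|H|,|H'|\le t.
\]
\end{lemma}

\begin{proof}
Let $Q$ be a cube inside an open Weyl chamber, and let $\mu_{z,g,t,Q}$ be the distribution of $z\cdot ge^H$ for $H$ uniform in $tQ$. Let $\alpha$ be a root that is negative on $Q$, and let $u=\exp Y$ with $Y\in\fg_\alpha$. Let $\psi\in C_c(\cZ)$ satisfy $|\psi(z\cdot g')-\psi(z)|\le C\,d(g',1)$ for all $z,g'$. Such functions are dense, by convolution. Put
\[
\Delta_H(g)=\psi(z\cdot ge^Hu)-\psi(z\cdot ge^H).
\]
Take $H,H'\in tQ$ with $\alpha(H)\le\alpha(H')$, and put $y=\exp(e^{\alpha(H)}Y)$. Then $e^Hu=ye^H$, so a change of variables gives
\[
\mathbb E(\Delta_H\Delta_{H'})=\int\psi(z\cdot ge^H)\bigl[(\mathsf p\Delta_{H'})(gy^{-1})-(\mathsf p\Delta_{H'})(g)\bigr]\,dg .
\]
Since $y^{-1}e^{H'}=e^{H'}\exp(-e^{\alpha(H-H')}Y)$, this is $O(e^{-|\alpha(H-H')|})$. Averaging over $H$ and $H'$, we get
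\begin{equation}\label{eq:var}
\mathbb E\Bigl|\int\bigl(\psi(z'\cdot u)-\psi(z')\bigr)\,d\mu_{z,g,t,Q}(z')\Bigr|^2=O(1/t),
\end{equation}
uniformly in $z$.

It suffices to prove the lemma for $t=2^j$. If it fails, there are $\delta>0$, points $z_i\in\cZ_0$ and integers $j_i$ with $\sum2^{-j_i}<\infty$, such that with probability at least $\delta$ the inequality fails for $z_i$ at some $t=2^j$ with $j\ge j_i$. With probability at least $\delta$, this happens for infinitely many $i$.

Let $Q$ range over the rational cubes in open chambers, and let $\psi$ and $Y$ range over countable dense sets. The right side of \eqref{eq:var} is summable over all $i$ and all $t=2^j$ with $j\ge j_i$. So, almost surely, the corresponding integrals tend to zero. Almost surely, too, the projections of $\mu_{z,g,t,Q}$ to $G/\Gamma$, which do not depend on $z\in\cZ_0$, converge to Haar measure. We can therefore fix one $g$ and, after passing to a subsequence, scales $t_i\to\infty$ with two properties. First, the inequality fails for $(z_i,g,t_i)$. Second, for each $Q$ the measures $\mu_{z_i,g,t_i,Q}$ are tight and all their limits lie in $\mathcal M$. Here invariance under $A$ comes from the F{\o}lner property of $t_iQ$.

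The pseudo-metrics
\[
d_i(H,H')=t_i^{-1}d\bigl(F_i(ge^{t_iH}o),F_i(ge^{t_iH'}o)\bigr)
\]
are uniformly Lipschitz, so a subsequence converges locally uniformly to some $d_\infty$. Fix $V\in\fa$ and $\eps_1>0$, and let $\Theta=\Theta_{V,t}$ be given by Lemma~\ref{lem:lyap} for $\eps_1$. The triangle inequality gives
\[
d_i(H,H+V)\le\int_0^1\Theta\bigl(z_i\cdot ge^{t_i(H+sV)}\bigr)\,ds+O(1/t_i).
\]
The averages of the bounded functions $H\mapsto\Theta(z_i\cdot ge^{t_iH})$ have upper limit at most $|V|+\eps_1$ on every cube $Q$ as above, and hence on every ball. So $d_\infty(H,H+V)\le|V|+\eps_1$ on average over every ball, and by continuity everywhere. Thus $d_\infty(H,H')\le|H-H'|$, which contradicts the choice of $t_i$.
\end{proof}

\begin{lemma}\label{lem:lower}
Put $x_t^\pm=ge^{\pm tH_0}o$. For each $\eps>0$, eventually
\[
|\kappa(F(x_t^+))-tH_0|\le\eps t\quad\text{and}\quad d(F(x_t^+),F(x_t^-))\ge(2-\eps)t.
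\]
\end{lemma}

\begin{proof}
It suffices to treat integers $t$. Suppose that $g_1,g_2\in U$ give points $x_t^+$ in the same unit ball, and write $g_1^{-1}g_2=n^-man$. Then $e^{-tH_0}n^-e^{tH_0}$ is bounded, which confines $n^-$ to a set of measure $O(e^{-vt})$. The same condition on $x_t^-$ confines $n$ to such a set. So $x_t^+$ lies in a given unit ball with probability $O(e^{-vt})$, and $(x_t^+,x_t^-)$ lies in a given product of unit balls with probability $O(e^{-2vt})$.

Let $\delta>0$ be small. By shallowness and Lemma~\ref{lem:upper}, eventually both $x_t^\pm$ lie within $\delta t$ of $\Gamma o$ and both $F(x_t^\pm)$ lie in $B(o,(1+\delta)t)$. We restrict to this event. By \eqref{eq:count}, the two probability bounds then hold also for $F(x_t^+)$ and $(F(x_t^+),F(x_t^-))$, at the cost of a factor $e^{C\delta t}$.

In polar coordinates the volume density is at most $Ce^{2\rho(H)}$. If $|H|\le(1+\delta)t$ and $|H-tH_0|>\eps t$, then $\langle H_0,H\rangle\le(1-\eps^2/4)t$, provided that $\delta$ is small. So the first inequality fails with probability at most $t^Ce^{(C\delta-v\eps^2/4)t}$.

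The operator on $L^2(X)$ with kernel $\mathbf 1_{d(x,y)\le R}$ has norm at most $C(1+R)^Ce^{vR/2}$. This follows from the Schur test and Harish-Chandra's bound $\Xi(e^H)\le C(1+|H|)^Ce^{-\rho(H)}$ for $H\in\fa^+$ \cite{GV}. Apply it to the indicator function of $B(o,(1+\delta)t)$. The set of pairs in this ball at distance at most $(2-\eps)t$ then has volume at most $t^Ce^{(2+\delta-\eps/2)vt}$, and so does its unit neighborhood. So the second inequality fails with probability at most $t^Ce^{(C\delta-v\eps/2)t}$.

For small $\delta$ both bounds are summable in $t$, and they do not depend on $z$.
\end{proof}

Let $\xi_0\in\partial X$ be the endpoint of the ray $e^{tH_0}o$. The orbit $\cF=G\xi_0\cong K/M$ is preserved by all isometries of $X$. For $\xi\in\cF$, let $\partial F(\xi)$ be the limit of $F$ along a ray to $\xi$, if it exists. It does not depend on the ray.

\begin{prop}\label{prop:bdry}
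For each $z\in\cZ_0$ there is an isometry $\theta_z$ of $X$ with $\partial F=\theta_z$ almost everywhere on $\cF$.
\end{prop}

\begin{proof}
Fix $z$. As $\mathsf p$ is arbitrary, the conclusions of Lemmas~\ref{lem:upper} and~\ref{lem:lower} hold for almost every $g\in G$, for every $\eps$ and all large $t$. They also hold for the right translates of $g$ by representatives of $W$. Fix such a $g$.

By Kaimanovich's criterion \cite{Kai}, a Lipschitz path $y_t$ for which $\kappa(y_t)/t$ converges to $H_0$ stays within $o(t)$ of a ray $ke^{tH_0}o$. So for each $V\in WH_0$, the path $F(ge^{tV}o)$ sublinearly tracks a unit speed ray to a point $\xi_V\in\cF$. By Lemma~\ref{lem:lower}, $\xi_V$ and $\xi_{-V}$ are at Tits distance $\pi$. Let $E$ be the unique maximal flat whose boundary contains the regular points $\xi_{\pm H_0}$.

Take any asymptotic cone of $X$ with constant base point. It is a Euclidean building, and the cone $E_\infty$ of $E$ is an apartment \cite{KlL}. By Lemma~\ref{lem:upper}, $H\mapsto F(ge^Ho)$ induces a $1$-Lipschitz map $\Phi$ from $\fa$ to the cone. For $V\in WH_0$, the path $t\mapsto\Phi(tV)$ is a unit speed line. Its two Busemann functions satisfy
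\[
b_\pm(\Phi(H))\le\mp\langle H,V\rangle,\qquad b_++b_-\ge0 .
\]
So equality holds, and $\Phi(H)$ lies in the parallel set of the line. For $V=H_0$ the line is regular, and its parallel set is $E_\infty$. Hence $\Phi(\fa)\subset E_\infty$, and
\[
\langle\Phi(H),\Phi(V)\rangle=\langle H,V\rangle\qquad(H\in\fa,\ V\in WH_0).
\]
Since $WH_0$ spans $\fa$, the map $\Phi$ is a linear isometry onto $E_\infty$. By convexity of the distance to $E$, each $\xi_V$ lies in $\partial E$. These points determine $\Phi$ independently of the chosen cone. It follows that
\[
F(ge^Ho)\sim g'e^{\lambda_gH}o
\]
for some $g'\in G$ and some orthogonal $\lambda_g$ that permutes $WH_0$. We normalize so that $\lambda_gH_0=H_0$. Then $\lambda_g$ preserves $\fa^+$, which is the Voronoi cell of $H_0$ in $WH_0$. So $\lambda_gH=\lim\kappa(F(ge^{tH}o))/t$ for $H\in\fa^+$. In particular, $\lambda_g$ depends only on the coset $gN$.

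By Fubini's theorem we can choose $g$ so that, for almost every $n\in N$, the element $gn$ is shallow and has the property just proved. Then $z\cdot g$ is $\lambda$-straight for an orthogonal $\lambda$. Proposition~\ref{prop:straight} gives an isometry $\theta_z$ with $F(gne^Ho)\sim\theta_z(gne^Ho)$ for almost every $n$. The endpoints of the corresponding rays $gne^{-tH_0}o$ form a conull subset of $\cF$.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is $C$ such that $d(\theta_zo,o)\le C$ for all $z\in\cZ_0$ and all choices of $\theta_z$.
\end{lemma}

\begin{proof}
In polar coordinates $ke^Ho$, the metric of $X$ in the direction of a root $\alpha$ is scaled by $\sinh\alpha(H)$. By Lemma~\ref{lem:lower}, the $K/M$-coordinate of the Lipschitz path $F(x_t^+)$ therefore eventually moves with speed at most $Ce^{-ct}$, for a fixed $c>0$. Together with the estimate for $\kappa$, this shows that $F(x_t^+)\to\theta_z(g\xi_0)$ in $X\cup\partial X$ in probability, uniformly in $z$. For fixed $t$, the point $F(x_t^+)$ depends continuously on $z$. So if $z_i\to z$, then $\theta_{z_i}(g\xi_0)\to\theta_z(g\xi_0)$ in probability.

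Suppose that the lemma fails. By compactness there is a sequence $z_i\to z$ with $\theta_{z_i}o\to\infty$. Write $\theta_{z_i}=k_ie^{H_i}k_i'$, where $k_i,k_i'$ are isometries fixing $o$ and $H_i\to\infty$ in $\fa^+$. On the open cell $N^-\xi_0\cong\fn^-$, the element $e^{H_i}$ acts linearly with eigenvalues $e^{-\alpha(H_i)}$, $\alpha>0$. Along a subsequence, $k_i$ and $k_i'$ converge, and these linear maps converge to a singular one. So $\theta_{z_i}$ converges almost everywhere on $\cF$ to a map whose image is null. This is impossible, because $\theta_z$ is a diffeomorphism of $\cF$ and $g\xi_0$ has an absolutely continuous distribution.
\end{proof}

\section{Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
After rescaling the metrics we are in case (N). Apply Proposition~\ref{prop:N} and Lemma~\ref{lem:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $f(1)=o$. The lattice $\Gamma$ is virtually a product of irreducible lattices of rank at least two, so the orbit map $\Gamma\to X$ is a quasi-isometric embedding \cite{LMR}. Hence $\gamma o\mapsto f(\gamma)$ is Lipschitz for the metric of $X$. A Lipschitz map from a subset of a metric space to a homogeneous Hadamard manifold has a Lipschitz extension to the whole space \cite{LPS}. So we obtain a Lipschitz map $F:X\to X$ with $F(\gamma o)=f(\gamma)$. For suitable $L$ and $J$, the pair $z=(F,\Gamma)$ lies in $\cZ_0$.

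Let $\theta=\theta_z$ be given by Proposition~\ref{prop:bdry}. For $\gamma\in\Gamma$, the point $z\cdot\gamma$ also lies in $\cZ_0$, and we may take $\theta_{z\cdot\gamma}=b(z,\gamma)^{-1}\theta\gamma$. Since $b(z,\gamma)o=f(\gamma)$, Lemma~\ref{lem:bounded} gives
\[
d(\theta\gamma o,f(\gamma))=d(\theta_{z\cdot\gamma}o,o)\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Uniform lattices, and non-uniform lattices in $\mathrm{PSL}_2(\R)$, are covered by Example~\ref{ex:free}. So let $G\ne\mathrm{PSL}_2(\R)$, and let $f:\Gamma\to\Gamma'$ be a coarse embedding between irreducible non-uniform lattices. If $G$ has rank one, apply Theorem~\ref{thm:B}. If $G$ has rank at least two and has a rank-one factor, apply Proposition~\ref{prop:Q} and Lemma~\ref{lem:crit}.

Suppose finally that $G$ has no rank-one factor. Apply Theorem~\ref{thm:C} to $\gamma\mapsto f(\gamma)o$. The isometry $\theta$ normalizes $G$, and $f$ is at bounded distance in $G$ from $\gamma\mapsto\theta\gamma\theta^{-1}$. So the lattice $\Lambda=\theta\Gamma\theta^{-1}$ has a bounded orbit through the base point of $\Gamma'\backslash G$.

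As $\Lambda$ is finitely generated and Zariski dense, the closure of this orbit is an orbit of a closed subgroup $\Lambda_1\supset\Lambda$, by the theorem of Benoist and Quint \cite{BQ}. The identity component of $\Lambda_1$ is normalized by $\Lambda$, so it is normal in $G$. If it were non-trivial, its orbit would be dense, because $\Gamma'$ is irreducible. This is impossible, since $\Gamma'\backslash G$ is not compact. So $\Lambda_1$ is discrete and the orbit is finite.

Thus $\Lambda\cap\Gamma'$ has finite index in $\Lambda$. It is therefore a lattice, and has finite index in $\Gamma'$. Hence $f$ is at bounded distance from an isomorphism between subgroups of finite index, and in particular it is a quasi-isometry.
\end{proof}

\end{document}
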